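\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pf}{\noindent\textit{Proof:} }
\newcommand{\done}{~~$\Box$\medskip}

\begin{document}
\pagestyle{plain}

\title{Deterministic Sublinear-Time Fourier Algorithms without a Frequency Grid or Gap}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An explicit set of $k\cdot 2^{O((\log\log (kF/\eta))^3)}$ points in $[0,1]$ is constructed from which every sum of $k$ exponentials with frequencies bounded by $F$ can be stably reconstructed to accuracy $\eta$. The frequencies may be any complex numbers and may be arbitrarily close to one another. The reconstruction is deterministic, and its runtime obeys the same almost linear bound. A variant that takes about $k^{3/2}$ time amplifies bounded sample errors by only a polylogarithmic factor and satisfies an $l^2$, $l^1/\sqrt{k}$ error bound. Earlier deterministic algorithms needed $k^2$ samples, together with integer or well separated frequencies. The main tool is a small family of hash functions on the integers, built from products of primes, that can be applied to a spectrum by sampling.
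\end{abstract}

\section{Introduction}
\label{sec:intro}

This paper studies the reconstruction of an exponential sum
\begin{equation}
X(t)=\sum_{j=1}^k a_j \exp(\lambda_j t),\qquad a_j,\lambda_j\in\C,\quad |\lambda_j|\le F,
\label{eq:sum}
\end{equation}
from inexact samples in $[0,1]$. We ask for one explicit set of sample points, and one deterministic algorithm, that work for every such $X$ and every admissible perturbation. The number of points and the runtime should both be close to $k$, and should depend only weakly on $F$.

Our starting point is the algorithm of Iwen \cite{Iwen13} for integer frequencies. Let $\sigma_k(x)_p$ denote the $l^p$ error of a best $k$-term approximation to a vector $x$.

\begin{thm} \textrm{\textbf{(See \cite{Iwen13}).}}
Let $f$ be periodic, let $x\in\C^N$ hold its Fourier coefficients in a band of $N$ integers, and let $\nu$ be the $l^1$ norm of its other coefficients. With $O(k^2\log^4N)$ samples and operations one can deterministically compute a $2k$-sparse $z$ such that
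$$\|x-z\|_2\le \sigma_k(x)_2+11\,\sigma_k(x)_1/\sqrt{k}+22\sqrt{k}\,\nu.$$
\label{thm:Iwen}
\end{thm}

This result has two limitations. Its cost is quadratic in $k$, and it relies on the integer grid. Off the grid even one exponential has many significant Fourier coefficients, and a cluster of nearby frequencies can carry enormous coefficients $a_j$ that nearly cancel.

We address both limitations. Our signals have the form $X+g$, where the tail
\begin{equation}
g(t)=\int_{-F}^{F}\exp(\mathrm{i}\xi t)\,d\mu(\xi),\qquad W=\|\mu\|,
\label{eq:tail}
\end{equation}
is given by a complex measure of total variation $W$. Thus $W$ plays the part of $\sigma_k(x)_1$. Each sample may also be changed adversarially by at most $\nu$. Write $\tilde O$ for bounds that omit powers of $\log(kF/\eta)$, and $O^*$ for bounds that omit a factor $2^{O((\log\log(kF/\eta))^3)}$. Our main result, Theorem~\ref{thm:Main}, gives for each $p\in[1,2]$ an explicit set of $O^*(k)$ points and a deterministic algorithm with runtime $O^*(k^{2-1/p})$ whose output $\tilde f$ satisfies
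$$\|X+g-\tilde f\|_{L^2[0,1]}\le O\big(k^{1/p-1}\big)\,W+\tilde O\big(k^{1/p-1/2}\big)\,\nu+\eta R.$$
Here $R$ is any given upper bound for $\sup_{[0,1]}|X|+W+\nu$. Nothing is assumed about the spacing of the $\lambda_j$ or the size of the $a_j$.

\subsection{Results and Related Work}

For integer frequencies, randomized algorithms need only $\tilde O(k)$ time \cite{HIKP}, but their guarantees hold for each signal separately. The deterministic algorithms of \cite{Iwen13,MZIC,LN} are all quadratic in $k$. Both \cite{MZIC} and \cite{LN} connect this bottleneck with the explicit construction of matrices having the restricted isometry property. We do not construct such matrices. Cheraghchi and Indyk \cite{CI} obtained $k^{1+\alpha}\log^{O(1)}N$ time and an $l^1$, $l^1$ bound for the Walsh--Hadamard transform, using condensers that are linear over $\mathbb{F}_2$. As noted in \cite{LN}, their method does not carry over to cyclic groups.

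Reconstruction without a frequency gap was first achieved in polynomial time by Chen, Kane, Price and Song \cite{CKPS}. The sample complexity was lowered to $\tilde O(k^4)$ in \cite{SSWZ}. Cai, Chen, Shao and Wang \cite{CCSW} recently reached $\tilde O(k)$ samples and time for real frequencies and constant relative accuracy. All of these algorithms sample at random. This lets them tolerate arbitrary $L^2$ noise, which no fixed finite sample set can do. The deterministic algorithm of \cite{LSX} requires a gap and is quadratic in $k$. Table~\ref{tab:Compare} compares these results with ours.

\begin{table}[tb]
\begin{center}\small
\begin{tabular}{|l|c|c|c|c|c|c|}
\hline
\textbf{Result} & \textbf{Frequencies} & \textbf{Points} & \textbf{Decoder} & \textbf{Samples} & \textbf{Runtime} & \textbf{Error}\\
\hline
\cite{HIKP} & integer & random & w.h.p. & $\tilde O(k)$ & $\tilde O(k)$ & $l^2$, $l^2$\\
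\cite{CCSW} & real, no gap & random & w.h.p. & $\tilde O(k)$ & $\tilde O(k)$ & $L^2$ noise\\
\hline
\cite{Iwen13} & integer & explicit & D & $\tilde O(k^2)$ & $\tilde O(k^2)$ & $l^2$, $l^1/\sqrt k$\\
\cite{LN} & integer & explicit & D & $\tilde O(k^2)$ & $\tilde O(k^2)$ & $l^\infty$, $l^1/k$\\\hline
Thm.~\ref{thm:Main}, $p=1$ & complex, no gap & explicit & D & $O^*(k)$ & $O^*(k)$ & $O(W)+\tilde O(\sqrt k)\nu$\\
Thm.~\ref{thm:Main}, $p=2$ & complex, no gap & explicit & D & $O^*(k)$ & $O^*(k^{3/2})$ & $O(W/\sqrt k)+\tilde O(1)\nu$\\
Thm.~\ref{thm:Main}, $p=2$ & complex, no gap & explicit & w.h.p. & $O^*(k)$ & $O^*(k)$ & $O(W/\sqrt k)+\tilde O(1)\nu$\\
\hline
\end{tabular}
\end{center}
\caption{Sparse Fourier algorithms. D means deterministic. Additive precision terms are omitted.}
\label{tab:Compare}
\end{table}

The main difficulty is that sampling can only implement hash functions of the form $\omega\mapsto(\theta_1\omega,\dots,\theta_d\omega)\bmod 1$, and that filtering then costs a factor exponential in $d$. We build a suitable family with $d=O(\log\log N)$. It applies Trevisan's extractor \cite{Tre}, with the weak designs of \cite{RRV}, twice to the Chinese Remainder code. The two applications are then fused into a single multiplier $\theta$. Repeated extraction follows \cite{WZ}, and our moment estimate is of the kind used in \cite{BR}.

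Several other ideas are also borrowed. Combining hashing with noise reduction at several scales goes back to \cite{GSTV}, and extractors were used for explicit sparse recovery in \cite{Indyk}. Within each hash cell we use a form of Iwen's voting and median procedure. The filter in Lemma~\ref{lem:Compress} is the continuous version of Ostrovskii's Christoffel filter \cite{Ost}. Dyadic decompositions that handle the ends of the interval appear in \cite{Ost,CCSW}.

Our results fall short of a deterministic $\tilde O(k)$ algorithm in two ways. The overhead is quasi-polylogarithmic rather than polylogarithmic, so Theorem~\ref{thm:Iwen} remains better for very small $k$. Also, for $p=2$ the deterministic runtime has exponent $3/2$, and we reach exponent $1$ only by randomizing the decoder. Unlike \cite{Iwen13}, we need a precision parameter and an upper bound on the size of the signal.

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:hash} constructs the hash family, and Section~\ref{sec:Recov} uses it to recover integer frequencies. Section~\ref{sec:Gap} proves the main theorem. Section~\ref{sec:HighDim} treats discrete and multidimensional transforms, and Section~\ref{sec:Conc} concludes.

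\section{Notation and Setup}
\label{sec:prelim}

We write $e(t)=\exp(2\pi \mathrm{i}t)$ and $[N]=\{0,\dots,N-1\}$, and $\log$ is taken to base $2$. The bandwidth $N$ is assumed to exceed a large absolute constant, and $n=\lceil\log N\rceil$. The letters $C,c,c_1,c_2$ denote positive absolute constants, and $C$ may change from line to line. In Sections~\ref{sec:hash}, \ref{sec:Recov} and~\ref{sec:HighDim}, $O^*$ omits a factor $2^{O((\log\log(N/\eta))^3)}$, where $\eta\in(0,1/2]$. Arithmetic, comparisons and the exponential function have unit cost.

Vectors are indexed by $[N]$. The number of nonzero entries of $z$ is $\|z\|_0$, and $z_{(k)}$ is obtained by keeping $k$ entries of largest magnitude. Since $\|z-z_{(k)}\|_p\le\|z-x_{(k)}\|_p$, we have
\begin{equation}
\|x-z_{(k)}\|_p\le\sigma_k(x)_p+2\|x-z\|_p.
\label{eq:prune}
\end{equation}

A \emph{hashing} of rank $d$ is a list $H=((\theta_1,Q_1),\dots,(\theta_d,Q_d))$ of rationals $\theta_i$ and positive integers $Q_i$. It places $\omega\in[N]$ in the \emph{cell} $b=(b_1,\dots,b_d)$ given by
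$$b_i=\lfloor Q_i\theta_i\omega+1/2\rfloor \bmod Q_i,$$
and we then write $\omega\in b$. There are $B=Q_1\cdots Q_d$ cells. The hashing of rank $0$ has one cell.

\section{A Specialized Hashing Construction}
\label{sec:hash}

Set $\ell=\lceil128\log n\rceil$, $P=2^\ell$ and $Y=n^2P$. By Chebyshev's estimates, the interval $(P,Y]$ contains at least $nP$ primes. Label $nP$ of them as $q_{i,u}$, with $1\le i\le n$ and $u\in\{0,1\}^\ell$.

Next choose $\ell$-element sets $D_1,\dots,D_n\subset[2\ell^2]$ such that $\sum_{j<i}2^{|D_i\cap D_j|}\le2(i-1)$ for all $i$. This is a weak design \cite{RRV}. To find one, divide $[2\ell^2]$ into $\ell$ blocks of size $2\ell$ and let each set contain one element of each block. A random choice of $D_i$ has $\E\,2^{|D_i\cap D_j|}=(1+1/(2\ell))^\ell<2$, so the sets can be found one at a time by exhaustive search.

A \emph{seed} is a string $y\in\{0,1\}^{2\ell^2}$. Expectations over seeds are uniform. Define
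$$q_i(y)=q_{i,\,y|_{D_i}},\qquad M_t(y)=q_1(y)\cdots q_t(y).$$
The design gives the following property.
\begin{itemize}
\item[(T)] Fix $i$ and the bits of $y$ outside $D_i$. As the other bits vary, $q_i(y)$ runs through $P$ distinct primes, while all values of $M_{i-1}(y)$ divide a single integer $V\le Y^{2(i-1)}$.
\end{itemize}
Indeed, $q_j(y)$ takes only $2^{|D_i\cap D_j|}$ values for each $j<i$.

Our first lemma shows that reduction modulo $M_t(y)$ turns any large set into a fairly dense distribution.

\begin{lem}
Let $1\le t\le n$, and let $\omega$ be uniform on a set $S\subseteq[N]$ with $|S|\ge Y^{2t+1}$. Call a residue modulo $M_t(y)$ heavy if its probability exceeds $Y^{-15t/16}$, and let $\kappa_y$ be the total probability of the heavy residues. Then $\E_y\kappa_y\le1/2$.
\label{lem:Dense}
\end{lem}

\pf Let $\mathsf{H}$ denote Shannon entropy. Fix $i\le t$ and the bits outside $D_i$, and take $V$ from (T). Draw $\omega'$ uniformly from the elements of $S$ congruent to $\omega$ modulo $V$. Then $\omega'=\omega$ with probability at most $V/|S|\le1/P$. Otherwise $\omega-\omega'$ has fewer than $n$ prime factors. Hence $\omega\equiv\omega'\pmod{q_i(y)}$ with probability at most $2n/P$, where the remaining bits of $y$ are random. Entropy is at least collision entropy, so Jensen's inequality gives
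$$\E\,\mathsf{H}\big(\omega\bmod q_i(y)\,\big|\,\omega\bmod M_{i-1}(y)\big)\ge\E\,\mathsf{H}\big(\omega\bmod q_i(y)\,\big|\,\omega\bmod V\big)\ge\log\frac{P}{2n}.$$
By the chain rule, $\E_y\mathsf{H}(\omega\bmod M_t(y))\ge t(\log Y-3\log n-1)$.

On the other hand, there are at most $Y^t$ residues, and at most $Y^{15t/16}$ of them are heavy. Thus $\mathsf{H}(\omega\bmod M_t(y))\le1+(1-\kappa_y/16)\,t\log Y$. Comparing the two bounds gives
$$\E_y\kappa_y\le\frac{16(3\log n+2)}{130\log n}\le\frac12.~~\Box$$

The second lemma shows that a dense distribution is equidistributed modulo a shorter product of the same kind. For a nonnegative measure $\rho$ on $\Z$ with total mass $\|\rho\|$, put
$$\Delta_q(\rho)=\sum_{h=0}^{q-1}\big|\rho(h+q\Z)-\|\rho\|/q\big|.$$

\begin{lem}
Let $t=48t'\le n$. Let $\mu$ be a nonnegative measure on $[Y^t]$ with $\|\mu\|\le1$ and all point masses at most $Y^{-15t/16}$. Write $\mu$ as a sum of at most $Y^{t'}$ nonnegative measures $\mu_u$. Then
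$$\E_y\sum_u\Delta_{M_{t'}(y)}(\mu_u)\le1/10.$$
\label{lem:Equi}
\end{lem}

\pf For coprime $M$ and $q$, the triangle inequality gives
$$\Delta_{Mq}(\rho)\le\Delta_M(\rho)+\sum_{a=0}^{M-1}\Delta_q(\rho|_{a+M\Z}).$$
Moreover $\Delta_q$ is subadditive. So fix $i\le t'$ and the bits outside $D_i$, and split each $\mu_u$ by residue classes modulo the integer $V$ from (T). This gives at most $Y^{3t'}=Y^{t/16}$ pieces $\rho$. It suffices to prove $\sum_\rho\E_q\Delta_q(\rho)\le1/(10n)$, where $q$ is uniform on $P$ distinct primes not exceeding $Y$.

Consider one piece. By subtracting the mean from a sign function, we can write $\Delta_q(\rho)=\sum_z\rho(z)\phi_q(z)$, where $\phi_q$ has period $q$, mean zero, and $|\phi_q|\le2$. Let $\Phi=\E_q\phi_q$ and $m=t/2$, which is even.

Expand $\Phi^m$ as an average over $m$-tuples of primes. Each term is bounded by $2^m$ and has period at most $Y^m$. By the Chinese Remainder Theorem its mean vanishes if some prime occurs exactly once. At most $P^{m/2}(m/2)^m$ tuples have no such prime. Therefore
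$$Y^{-t}\sum_{z\in[Y^t]}\Phi(z)^m\le2^m\left(\Big(\frac{m}{2\sqrt P}\Big)^m+Y^{m-t}\right)\le\Big(\frac{t}{\sqrt P}\Big)^m.$$
H\"older's inequality now gives $\E_q\Delta_q(\rho)\le\|\rho\|^{1-1/m}\,Y^{1/8}\,t/\sqrt P$. It also gives $\sum_\rho\|\rho\|^{1-1/m}\le(Y^{t/16})^{1/m}=Y^{1/8}$. The total is at most $Y^{1/4}t/\sqrt P\le n^{3/2}P^{-1/4}\le1/(10n)$.\done

The composite map $\omega\mapsto(\omega\bmod M)\bmod Q$ is not a homomorphism, so it cannot be implemented by sampling. The next lemma replaces it by a hashing of rank one.

\begin{lem}
Let $t=48t'\le n$. For independent seeds $y,y'$ put
$$M=M_t(y),\qquad Q=M_{t'}(y'),\qquad\theta=\lfloor M/Q+1/2\rfloor/M.$$
If $S\subseteq[N]$ and $|S|\ge Y^{2t+1}$, then the expected fraction of the cells of $(\theta,Q)$ that contain at least $|S|/(8Q)$ elements of $S$ is at least $1/8$.
\label{lem:Round}
\end{lem}

\pf Let $\omega$ be uniform on $S$ and let $z=\omega\bmod M$. Put $\beta=Q\theta-1$, so that $|\beta|\le Q/(2M)$. Since $\theta(\omega-z)$ is an integer, the cell of $\omega$ is
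$$z+\lfloor\beta z+1/2\rfloor\bmod Q.$$
Divide $[0,M)$ into $Y^{t'}$ intervals of equal length. This division does not depend on $y'$. As $Q\le Y^{t'}$, the term $\lfloor\beta z+1/2\rfloor$ takes at most two values on each interval.

Let $\mu$ be the law of $z$ with the heavy residues removed, and let $\mu_u$ be its restriction to the $u$th interval. Whenever a class modulo $Q$ has $\mu_u$-mass above $\|\mu_u\|/Q$, scale $\mu_u$ down on that class to this value. The resulting measure $\mu'$ gives each cell mass at most $2/Q$. By Lemmas~\ref{lem:Dense} and~\ref{lem:Equi},
$$\E\|\mu'\|=\E\Big(1-\kappa_y-\tfrac12\sum_u\Delta_Q(\mu_u)\Big)\ge0.45.$$
If a fraction $\chi$ of the cells have $\mu'$-mass at least $1/(8Q)$, then $\|\mu'\|\le2\chi+1/8$. Hence $\E\chi\ge1/8$. Finally, $\mu'$ is dominated by the law of $z$.\done

\begin{thm}
There is an integer $\Gamma=n^{O(1)}$ with the following property. For every $J\ge1$ one can list, in $2^{O(\log^3n)}$ time, a family $\mathcal H_J$ of hashings of rank $O(\log n)$ with at most $J$ cells. For every $v\in[0,\infty)^N$ with $\|v\|_0\le J$, some $H\in\mathcal H_J$ satisfies
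$$\sum_b\max_{\omega\in b}v_\omega\ge\|v\|_1/\Gamma.$$
\label{thm:Hash}
\end{thm}

\pf For each power of two $j\le\min(J,N)$, include every hashing that the following process can produce. Start with $K_0=j$. While $K_i\ge Y^{97}$, let $t$ be the largest multiple of $48$ with $Y^{2t+1}\le K_i$, append any pair $(\theta_{i+1},Q_{i+1})$ from Lemma~\ref{lem:Round}, and set $K_{i+1}=K_i/(8Q_{i+1})$.

In each round $K_i<Y^{2t+97}\le Y^{5t}$ and $Q_{i+1}\ge P^{t/48}\ge Y^{t/49}$. Thus $1\le K_{i+1}\le K_i^{1-1/245}$, and the process stops after $d=O(\log n)$ rounds. Each round has at most $2^{4\ell^2}$ choices, which bounds the size of the family. Also $j=8^dBK_d$, so $B\le J$.

Let $S$ be a set of $j$ frequencies. We claim that the pairs can be chosen so that, after round $i$, at least $8^{-i}Q_1\cdots Q_i$ cells each contain at least $K_i$ elements of $S$. For the inductive step, apply Lemma~\ref{lem:Round} to the part of $S$ in each such cell, and choose seeds that attain the average over these cells. At the end $S$ meets at least $8^{-d}B\ge j/(64^dY^{97})=j/n^{O(1)}$ cells.

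Let $v_j^*$ be the $j$th largest entry of $v$. Then $\|v\|_1\le\sum_jjv_j^*$, where $j$ runs over the powers of two above. So $jv_j^*\ge\|v\|_1/(n+1)$ for one of them. Take $S$ to index the $j$ largest entries.\done

\subsection{The Fourier Case}
\label{sec:Fourier}

We now show how sampling finds a nearly largest coefficient in every cell of a hashing.

\begin{lem}
Let $H\in\mathcal H_J$ and $1\le s\le N^2$. There is an explicit set $\mathcal T(H,s)$ of $Js^2n^{O(1)}$ points with the following property. Let $r\in\C^N$, and suppose that $\sum_\omega r_\omega e(\omega t)$ is known on $\mathcal T(H,s)$ to within $\nu$. In $Js^2n^{O(1)}$ time one can compute, for each cell $b$, a number $\zeta_b$ and (if $\zeta_b\ne0$) a frequency $\omega_b\in b$, such that
$$|\zeta_b-r_{\omega_b}|\le\epsilon_b,\qquad|\zeta_b|\ge\max_{\omega\in b}|r_\omega|-\epsilon_b,\qquad\sum_b\epsilon_b\le\frac{\|r\|_1}{s}+n^{c_1}\sqrt J\,\nu$$
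for some numbers $\epsilon_b\ge0$.
\label{lem:Query}
\end{lem}

\pf We use the Fej\'er kernel
$$\mathcal F_Q(\xi)=\frac1Q\sum_{|u|<Q}\Big(1-\frac{|u|}{Q}\Big)e(u\xi)=\Big(\frac{\sin\pi Q\xi}{Q\sin\pi\xi}\Big)^2,\qquad w_b(\omega)=\prod_{i=1}^d\mathcal F_{Q_i}\Big(\theta_i\omega-\frac{b_i}{Q_i}\Big).$$
The weights $w_b(\omega)$ are nonnegative and $\sum_bw_b(\omega)=1$. If $\omega\in b$ then $w_b(\omega)\ge\gamma:=(4/\pi^2)^d\ge n^{-O(1)}$.

Let $q$ range over the first $K=\lceil20sn/\gamma\rceil$ primes, and let $\tau$ range over $\{0,2^{-1},\dots,2^{-n}\}$. The sample points are
\begin{equation}
\tau+\frac aq+\sum_{i=1}^du_i\theta_i\bmod1,\qquad0\le a<q,\quad|u_i|<Q_i.
\label{eq:points}
\end{equation}
Fix $q$ and $\tau$. Multiply the samples by $q^{-1}\prod_iQ_i^{-1}(1-|u_i|/Q_i)$, add those whose indices $u_i$ agree modulo $Q_i$, and apply an FFT of size $q\times Q_1\times\dots\times Q_d$. With exact samples this gives
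$$A(b,q,h,\tau)=\sum_{\omega\equiv h\ (\mathrm{mod}\ q)}w_b(\omega)\,r_\omega\,e(\omega\tau)\qquad\text{for all }b,h.$$
Let $\tilde A$ be the array actually obtained. Each input to the FFT has error at most $\nu/(qB)$, so $\sum_{b,h}|\tilde A-A|^2\le\nu^2$ by Parseval's identity. Define
$$m_b=\sum_\omega w_b(\omega)|r_\omega|,\qquad\nu_b^2=\frac1K\sum_{q,h,\tau}|\tilde A-A|^2,\qquad\delta_b=\frac{10nm_b}{K}+4\nu_b.$$
Then $\sum_bm_b=\|r\|_1$ and $\sum_b\nu_b^2\le(n+1)\nu^2$.

For $\omega\in b$, call $q$ \emph{good} if $\tilde A(b,q,\omega\bmod q,\tau)$ lies within $\delta_b$ of $w_b(\omega)r_\omega e(\omega\tau)$ for every $\tau$. Any other frequency is congruent to $\omega$ modulo fewer than $n$ primes. So the weighted mass that collides with $\omega$ averages at most $nm_b/K$ over $q$. By two applications of Markov's inequality, the fraction of good primes is at least $1-1/10-1/16>3/4$.

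Suppose that $q$ is good and $w_b(\omega)|r_\omega|>2\delta_b$. The ratio of the entry at $\tau=2^{-i}$ to the entry at $\tau=0$ then has argument within $\pi/3$ of $2\pi\omega2^{-i}$. Given $\omega\bmod2^{i-1}$, the two possible values of $e(\omega2^{-i})$ are opposite. Hence the binary digits of $\omega$ can be read off in order.

In cell $b$, run this decoding for every pair $(q,h)$. Keep each frequency in $b$ that is produced by more than half of the primes. At most $2\max q$ frequencies are kept. Estimate $r_\omega$ for each of them by the median over $q$ of $\tilde A(b,q,\omega\bmod q,0)/w_b(\omega)$, treating real and imaginary parts separately. Return the estimate of largest magnitude, or $\zeta_b=0$ if nothing is kept.

Put $\epsilon_b=2\delta_b/\gamma$. Every estimate has error at most $\epsilon_b$, and every $\omega\in b$ with $|r_\omega|>\epsilon_b$ is kept. This proves the first two inequalities, and the third follows from the Cauchy--Schwarz inequality. The cost bounds hold because $K$ and $\max q$ are at most $sn^{O(1)}$.\done

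To form residuals we must also evaluate a known sparse polynomial at these points.

\begin{lem}
For fixed $q$ and $\tau$, the values of $\sum_\omega z_\omega e(\omega t)$ at all points in Equation~\ref{eq:points} can be computed to within $\eta\|z\|_1/N^2$ in $O^*(\|z\|_0+qB)$ time.
\label{lem:Eval}
\end{lem}

\pf See Appendix~\ref{app:Eval}.\done

\section{Fourier Reconstruction}
\label{sec:Recov}

In this section $x\in\C^N$, $1\le k\le N$ and $p\in[1,2]$. The samples of $f$ lie within $\nu$ of $\sum_\omega x_\omega e(\omega t)$. Algorithm~\ref{alg:Refine} improves a given approximation $z$ by removing the part of $x-z$ above a threshold that doubles from stage to stage. Later stages use fewer cells and more primes. The sample set $\mathcal T$ is the union of the sets $\mathcal T(H,s_i)$ that appear in line 6. It does not depend on $z$ or $R$.

\begin{algorithm}[tb]
\caption{\textsc{Refine}}\label{alg:Refine}
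\begin{algorithmic}[1]
\STATE \textbf{Input:} samples of $f$, a vector $z$, a number $R>0$
\STATE $I\leftarrow\lceil(\log k)/p\rceil$,\quad $m\leftarrow I+1$,\quad $U\leftarrow2n\Gamma$
\FOR{$i$ from $0$ to $I$}
\STATE $\vartheta_i\leftarrow2^iR/(32k)$,\quad $J_i\leftarrow64k\,2^{-ip}$,\quad $s_i\leftarrow128m^2U\,2^{i(p-1)}$
\FOR{$U$ steps}
\STATE For every $H\in\mathcal H_{J_i}$, apply Lemma~\ref{lem:Query} to $r=x-z$ with $s=s_i$
\STATE Select the $H$ that maximizes $G=\sum_b(|\zeta_b|-\vartheta_i)_+$
\STATE For each of its cells with $|\zeta_b|>\vartheta_i$, add $\zeta_b$ to $z_{\omega_b}$
\ENDFOR
\ENDFOR
\STATE Output $z$
\end{algorithmic}
\end{algorithm}

\begin{lem}
Suppose that the input satisfies $\|x-z\|_1\le R$. Suppose also that, at each step with $\|r\|_1\le2R$, the residual samples have error at most $\nu'$, where $n^{c_2}\sqrt k\,\nu'\le R$. Then the output $z'$ of Algorithm~\ref{alg:Refine} satisfies
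$$\|x-z'\|_p\le3k^{1/p-1}R.$$
If in addition $\|z\|_0\le k$ and $\sigma_k(x)_1\le R/32$, then $\|x-z'_{(k)}\|_1\le R/2$.
\label{lem:Refine}
\end{lem}

\pf Choose $c_2$ so that $n^{c_2}\ge512(n+1)^2Un^{c_1}$, and put
$$a_i=\frac{2^{-i(p-1)}R}{32m},\qquad e_i=\frac{a_i}{mU},\qquad\Psi_i=\sum_\omega(|r_\omega|-\vartheta_i)_+.$$
Since $p/2\ge p-1$, every query in stage $i$ has $\sum_b\epsilon_b\le e_i$ as long as $\|r\|_1\le2R$. An updated entry of $r$ has new magnitude at most $\epsilon_b$. So one step raises the magnitudes of the entries by at most $e_i$ in total, and all steps from stage $i$ onward raise them by at most $a_i$ in total. By induction, $\|r\|_1\le R+a_0\le2R$ at all times.

We claim that $\Psi_i\le a_i$ at the end of stage $i$, and hence $\Psi_i\le2a_i$ from then on. During stage $i$ at most $J_i$ entries exceed $\vartheta_i$ in magnitude. For $i=0$ this follows from $\|r\|_1\le2R$. For $i\ge1$ the number of such entries is at most $\Psi_{i-1}/\vartheta_{i-1}\le2a_{i-1}/\vartheta_{i-1}\le J_i$.

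We may therefore apply Theorem~\ref{thm:Hash} to $v_\omega=(|r_\omega|-\vartheta_i)_+$. With Lemma~\ref{lem:Query}, it shows that the selected hashing has $G\ge\Psi_i/\Gamma-e_i$. The update lowers $\Psi_i$ by at least $G-2e_i$. So each step replaces $\Psi_i$ by at most $(1-1/\Gamma)\Psi_i+3e_i$. After $U$ steps,
$$\Psi_i\le2R\exp(-2n)+3\Gamma e_i\le a_i,$$
where we used $2^{I(p-1)}\le2\sqrt k$. This proves the claim.

Now consider the final residual. The entries of magnitude at most $2\vartheta_0$ contribute at most $(2\vartheta_0)^{p-1}2R\le2k^{1-p}R^p$ to $\|r\|_p^p$. The entries exceeding $2\vartheta_i$ have $l^1$ norm at most $2\Psi_i\le4a_i$. Hence those in $(2\vartheta_i,4\vartheta_i]$ contribute at most $(4\vartheta_i)^{p-1}4a_i\le k^{1-p}R^p/(8m)$ for each $i<I$. Those above $2\vartheta_I$ contribute at most $(4a_I)^p\le k^{1-p}R^p/8$. Adding these gives the first assertion.

For the second, let $S$ be the union of the supports of $x_{(k)}$ and the input $z$. Outside $S$ the final residual has $l^1$ norm at most $\sigma_k(x)_1+a_0\le R/16$. On $S$ it has $l^1$ norm at most $2k\vartheta_0+2a_0\le R/8$. Equation~\ref{eq:prune} now gives $\|x-z'_{(k)}\|_1\le13R/32$.\done

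\begin{thm}
The set $\mathcal T$ has $k\cdot2^{O((\log\log N)^3)}$ points and can be listed within the same time bound. Suppose that $|f(t)-\sum_\omega x_\omega e(\omega t)|\le\nu$ on $\mathcal T$. Given these samples, $\eta$, and any $R\ge\|x\|_1+n^c\sqrt k\,\nu$, one can deterministically compute in $O^*(k^{2-1/p})$ time a vector $z$ with $\|z\|_0\le kn^{O(1)}$ and
\begin{equation}
\|x-z\|_p\le Ck^{1/p-1}\big(\sigma_k(x)_1+n^c\sqrt k\,\nu+\eta R\big).
\label{eq:GridError}
\end{equation}
\label{thm:Grid}
\end{thm}

\pf Let $c=c_2+1$, and let $\rho$ be the quantity in parentheses in Equation~\ref{eq:GridError}. For $l=0,\dots,\lceil\log(1/\eta)\rceil$, run Algorithm~\ref{alg:Refine} with $R_l=2^{-l}R$ and call its output $z^l$. The first run starts from $0$, and run $l+1$ starts from $z^l_{(k)}$.

Residual samples are formed with Lemma~\ref{lem:Eval}. Whenever $\|x-z\|_1\le2R$ we have $\|z\|_1\le3R$, so their error is at most $\nu'=\nu+3\eta R/N^2$. This satisfies $n^{c_2}\sqrt k\,\nu'\le\min(R,\rho)$.

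Let $l^*$ be the first index with $R_l<32\rho$. Applying Lemma~\ref{lem:Refine} inductively, we get $\|x-z^l\|_p\le3k^{1/p-1}R_l$ for all $l\le l^*$. Since $l^*$ is unknown, we use Lepski's rule \cite{Lep}. Output $z^l$ for the largest $l$ such that
$$\|z^l-z^{l'}\|_p\le6k^{1/p-1}R_{l'}\qquad\text{for all }l'\le l.$$
The index $l^*$ passes this test, so the chosen $l$ is at least $l^*$. Thus $\|x-z^l\|_p\le9k^{1/p-1}R_{l^*}$, which proves Equation~\ref{eq:GridError}.

It remains to bound the cost. We have $J_is_i^2\le k\,2^{i(p-2)}n^{O(1)}\le kn^{O(1)}$, which bounds $|\mathcal T|$. Each step adds at most $64k$ entries to $z$, so $\|z\|_0\le kn^{O(1)}$ throughout. There are $O^*(1)$ queries. By Lemmas~\ref{lem:Query} and~\ref{lem:Eval} each one costs $O^*(s_ik+J_is_i^2)$, and $s_i\le k^{1-1/p}n^{O(1)}$.\done

For $p=2$, Equation~\ref{eq:prune} shows that $z_{(k)}$ satisfies a bound of the form in Theorem~\ref{thm:Iwen}. Apart from the precision term, the factor $\sqrt k$ in front of $\nu$ has become polylogarithmic in $N$. The runtime exceeds $O^*(k)$ only because $z$ must be evaluated once for each of many primes. A randomized decoder can avoid this while keeping the sample set fixed.

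\begin{cor}
Let $\delta\in(0,1/2]$. For every input allowed in Theorem~\ref{thm:Grid}, a randomized algorithm that reads $f$ only on $\mathcal T$ achieves Equation~\ref{eq:GridError} with probability at least $1-\delta$ in $O^*(k\log(1/\delta))$ time.
\label{cor:Rand}
\end{cor}

\pf In each query, replace the $K$ primes by a fresh multiset of $K'$ primes drawn uniformly from them. For each $\omega$, more than $3/4$ of the $K$ primes are good. By Hoeffding's inequality, a strict majority of the multiset is good for every $\omega$, except with probability $N\exp(-K'/8)$. This is all that the decoding in Lemma~\ref{lem:Query} uses. So $K'=O^*(\log(1/\delta))$ suffices for all queries together, and each query now costs $O^*(K'(k+J_is_i))=O^*(K'k)$.\done

\section{Removing the Grid and the Gap}
\label{sec:Gap}

Let $\mathcal E(k,F)$ be the set of functions in Equation~\ref{eq:sum}. We need two facts about this class. The first says that, away from the ends of the interval, arbitrary frequencies can be exchanged for slightly more integer frequencies. The size of the original coefficients plays no role.

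\begin{lem}
Let $X\in\mathcal E(k,F)$ with $|X|\le R$ on $[0,1]$, and let $L$ be a positive integer. There is a trigonometric polynomial $\Pi$ of period $1$, with at most $16kL$ terms, such that $\|\Pi\|_{L^2[0,1]}\le R$ and $\|X-\Pi\|_{L^2[1/8,7/8]}\le2^{-L}R$.
\label{lem:Compress}
\end{lem}

\pf Put $a=1/(8L)$. The span $\mathcal V$ of the functions $\exp(\lambda_jt)$ is translation invariant and has dimension at most $k$. Let $\{v_i\}$ be an orthonormal basis of $\mathcal V$ in $L^2[0,a]$, with each $v_i$ set to zero outside $[0,a]$. Define
$$\varphi(u)=\frac1a\sum_i\int v_i(s)\overline{v_i(s-u)}\,ds.$$
This function is supported in $[-a,a]$. For fixed $t$ and $s$, the function $s'\mapsto X(t-s+s')$ lies in $\mathcal V$. Hence
$$(\varphi*X)(t)=\frac1a\int_0^a\sum_iv_i(s)\int_0^a\overline{v_i(s')}\,X(t-s+s')\,ds'\,ds=X(t).$$

For $\omega\in\Z$ we have $\hat\varphi(\omega)=a^{-1}\sum_i|\hat v_i(\omega)|^2$. Bessel's inequality gives $0\le\hat\varphi(\omega)\le1$, and Parseval's identity gives $\sum_\omega\hat\varphi(\omega)\le k/a$. So $\Omega=\{\omega:\hat\varphi(\omega)>1/2\}$ has at most $16kL$ elements.

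Let $X_0$ be the periodic extension of $X|_{[0,1)}$. The $L$-fold convolution $\varphi^{*L}$ is supported in $[-1/8,1/8]$, so $\varphi^{*L}*X_0=X$ on $[1/8,7/8]$. The Fourier coefficients of $\varphi^{*L}*X_0$ are $\hat\varphi(\omega)^L\hat X_0(\omega)$. Let $\Pi$ consist of the terms with $\omega\in\Omega$.\done

The second fact is a Markov inequality. Sharper ones are known for purely imaginary $\lambda_j$ \cite{Erd}, but any polynomial bound is enough here.

\begin{lem}
Every $X\in\mathcal E(k,F)$ satisfies $\sup_{[0,1]}|X'|\le Ck^3(k+F)\sup_{[0,1]}|X|$.
\label{lem:Markov}
\end{lem}

\pf See Appendix~\ref{app:Markov}.\done

We also need smooth windows. Let $\psi=0$ on $(-\infty,0]$, let $\psi=1$ on $[1,\infty)$, and let
$$\psi(t)=\frac{\exp(-1/t)}{\exp(-1/t)+\exp(-1/(1-t))}\qquad\text{for }0<t<1.$$
This function is increasing and belongs to the Gevrey class of order $2$. A compactly supported function in that class has a Fourier transform that decays like $\exp(-c'\sqrt{|\xi|})$ for some $c'>0$ (see \cite{Rod}).

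\begin{thm}
Let $k,F\ge2$, $p\in[1,2]$ and $\eta\in(0,1/2]$. One can list, in $O^*(k)$ time, a set $\mathcal T\subset[0,1]$ of $O^*(k)$ points with the following property. Let $X\in\mathcal E(k,F)$, let $g$ and $W$ be as in Equation~\ref{eq:tail}, and suppose that $|f-X-g|\le\nu$ on $\mathcal T$. Given $f|_{\mathcal T}$ and any $R\ge\sup_{[0,1]}|X|+W+\nu$, a deterministic algorithm computes in $O^*(k^{2-1/p})$ time a function $\tilde f$ with
\begin{equation}
\|X+g-\tilde f\|_{L^2[0,1]}\le Ck^{1/p-1}W+\log^C(kF/\eta)\,k^{1/p-1/2}\,\nu+\eta R.
\label{eq:MainError}
\end{equation}
The function $\tilde f$ is a sum of $O(\log(1/\eta))$ trigonometric polynomials, each restricted to an interval, with $\tilde O(k)$ terms in total. A randomized decoder on the same set $\mathcal T$ achieves Equation~\ref{eq:MainError} with probability at least $1-\delta$ in $O^*(k\log(2/\delta))$ time.
\label{thm:Main}
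\end{thm}

\pf Put $\alpha(t)=\psi(4t-1)$, $\beta(t)=\alpha(2t)-\alpha(t)$ and $J=\lceil2\log(2/\eta)\rceil$. On $[0,1]$ we have
$$\alpha(2^Jt)\,\alpha(2^J(1-t))=\alpha(t)\alpha(1-t)+\sum_{j=0}^{J-1}\big(\beta(2^jt)+\beta(2^j(1-t))\big).$$
The left side lies in $[0,1]$, and it equals $1$ outside a set of measure $2^{-J}$. Multiplying $X+g$ by it therefore causes an $L^2$ error of at most $\eta R/2$.

We treat the $2J+1$ terms on the right separately. For each of them substitute $t=s$, $t=2^{-j}s$ or $t=1-2^{-j}s$, with $s\in[0,1]$. The term becomes a window $\phi(s)$, equal to $\alpha(s)\alpha(1-s)$ or $\beta(s)$. In both cases $0\le\phi\le1$ and $\phi$ is supported in $[1/8,7/8]$. As functions of $s$, $X$ and $g$ keep the forms in Equations~\ref{eq:sum} and~\ref{eq:tail}, with the same $k$, $F$ and $W$. Let $h=\phi\cdot(X+g)$, regarded as a function of period $1$.

Let $N$ be an even integer of size $(kF/\eta)^{C_0}$, where $C_0$ is a large absolute constant. Let $x$ hold the coefficients $\hat h(\omega)$ for $-N/2\le\omega<N/2$. By Lemma~\ref{lem:Markov}, $\sup|h'|\le Ck^3(k+F)R$. The Cauchy--Schwarz inequality then bounds the $l^1$ norm of the remaining coefficients by $C\sup|h'|/\sqrt N\le RN^{-1/3}$. So $\phi f$ provides samples of the polynomial with coefficients $x$, with error at most $\nu_1=\nu+RN^{-1/3}$.

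Next we show that $x$ is compressible. Take $\Pi$ from Lemma~\ref{lem:Compress} with $L=2n$. Truncating the Fourier series of $\phi$ at degree $O(L^2)$ gives a polynomial $\phi_1$ with $\sup|\phi-\phi_1|\le2^{-L}$. Then $\phi_1\Pi$ has at most $k'=O(kn^3)$ terms, where we may take $k'\ge k$, and $\|\phi X-\phi_1\Pi\|_{L^2}\le2^{1-L}R$. The Fourier coefficients of $\phi(s)\exp(\mathrm{i}\xi s)$ have $l^1$ norm at most $C$, uniformly in $\xi$. Hence those of $\phi g$ have $l^1$ norm at most $CW$, and
$$\sigma_{k'}(x)_1\le CW+2^{1-L}\sqrt N\,R\le CW+R/N.$$

Shift the band to $[N]$ by multiplying the samples by $e(Ns/2)$. Apply Theorem~\ref{thm:Grid} with sparsity $k'$, precision $N^{-2}$, and the bound $NR\ge\|x\|_1+n^c\sqrt{k'}\,\nu_1$. Let $\tilde h$ be the resulting polynomial, shifted back. Since the $l^2$ norm is at most the $l^p$ norm,
$$\|h-\tilde h\|_{L^2[0,1]}\le Ck^{1/p-1}W+n^{O(1)}k^{1/p-1/2}\,\nu+n^{O(1)}\sqrt k\,RN^{-1/3}.$$

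Return each $\tilde h$ to the variable $t$, extend it by zero outside its interval, and let $\tilde f$ be the sum. An interval of length $2^{-j}$ scales the $L^2$ error by $2^{-j/2}$, and these factors have a bounded sum. For large $C_0$ the last terms above add up to at most $\eta R/2$. This proves Equation~\ref{eq:MainError}. The cost bounds follow from Theorem~\ref{thm:Grid}, and the randomized version follows from Corollary~\ref{cor:Rand} with failure probability $\delta/(2J+1)$.\done

One consequence is an explicit sampling inequality for the whole nonlinear class $\mathcal E(k,F)$.

\begin{cor}
There is an explicit set $\mathcal T\subset[0,1]$ of $k\cdot2^{O((\log\log(kF))^3)}$ points such that
$$\|X\|_{L^2[0,1]}\le\log^C(kF)\max_{t\in\mathcal T}|X(t)|\qquad\text{for all }X\in\mathcal E(k,F).$$
\label{cor:Sampling}
\end{cor}

\pf Let $M=Ck^3(k+F)$ be the constant in Lemma~\ref{lem:Markov}. That lemma implies $\sup|X|\le\sqrt{8M}\,\|X\|_{L^2}$. Apply Theorem~\ref{thm:Main} with $p=2$, $W=0$, $\eta=1/(8\sqrt{8M})$, $\nu=\max_{\mathcal T}|X|$ and $R=2\sup|X|$. The data $f=0$ are admissible both for $X$ and for the zero function. Hence $\|X\|_{L^2}\le2\log^C(kF/\eta)\,\nu+\frac12\|X\|_{L^2}$.\done

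\section{Discrete and Higher Dimensional Fourier Transforms}
\label{sec:HighDim}

Theorem~\ref{thm:Grid} uses sample points off the grid. The interpolation method of \cite{MZIC} converts it into a result about vectors of any length.

\begin{cor}
Let $v_l=\sum_{\omega\in[N]}x_\omega e(\omega l/N)$, and let $R\ge\|x\|_1$ be given. From $O^*(k)$ fixed entries of $v$ one can deterministically compute, in $O^*(k^{2-1/p})$ time, a vector $z$ with $\|x-z\|_p\le Ck^{1/p-1}(\sigma_k(x)_1+\eta R)$.
\end{cor}

\pf Let $\chi(\xi)=\psi(\xi+1)\psi(2-\xi)$ and $\check\chi(u)=\int\chi(\xi)e(u\xi)\,d\xi$. By Poisson summation,
$$\sum_{\omega\in\Z}\chi(\omega/N)\,x_{\omega\bmod N}\,e(\omega t)=\sum_{l\in\Z}v_{l\bmod N}\,\check\chi(Nt-l).$$
Keeping $O(\log^2(N/\eta))$ terms on the right, and computing $\check\chi$ by the trapezoidal rule, evaluates this function to within $\eta R/N^2$ in $O^*(1)$ time. Its coefficient vector has length $3N$ and agrees with $x$ on $[N]$. That vector has $l^1$ norm at most $3R$ and best $3k$-term $l^1$ error at most $3\sigma_k(x)_1$. Apply Theorem~\ref{thm:Grid} to it, and restrict the output to $[N]$.\done

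Integer frequencies in $D$ dimensions reduce to one dimension, as they do in \cite{Iwen13}. If $f$ has frequencies in $[M]^D$, then $f(t,Mt,\dots,M^{D-1}t)$ has the same coefficients at distinct frequencies in $[M^D]$. So Theorem~\ref{thm:Grid} applies with $N=M^D$. The dependence on $D$ is then quasi-polynomial, whereas it is polynomial in \cite{Iwen13}.

Without a grid or a gap the situation is different. The next result shows that Corollary~\ref{cor:Sampling} has no analogue with a number of points polynomial in $k$ and $D$.

\begin{prop}
Let $k\le D$, and let $\mathcal T\subset[-1,1]^D$ be a nonempty set of at most $\frac14\exp(k/96)$ points. There is a sum $X$ of $k+1$ exponentials $\exp(\mathrm{i}\,\xi_j\cdot t)$, with real $\xi_j$ in the unit ball, such that $\|X\|_{L^2}>2^{k-1}\max_{\mathcal T}|X|$. Here $L^2$ refers to the uniform probability measure on $[-1,1]^D$.
\end{prop}

\pf By Hoeffding's inequality and a union bound, some $a\in\{-1,1\}^D$ satisfies $(a\cdot t)^2\le2D\ln(4|\mathcal T|)\le kD/48$ for all $t\in\mathcal T$. In the expansion of $(a\cdot t)^{2k}$ every term has nonnegative mean. Keeping only the terms in which $k$ coordinates appear twice each, we get
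$$\|(a\cdot t)^k\|_{L^2}^2\ge\binom Dk\frac{(2k)!}{6^k}\ge\Big(\frac{kD}{12}\Big)^k.$$
So the $L^2$ norm of $(a\cdot t)^k$ is at least $2^k$ times its maximum on $\mathcal T$. As $\epsilon\to0$, this polynomial is the uniform limit of the sums $\big((\exp(\mathrm{i}\epsilon\,a\cdot t)-1)/(\mathrm{i}\epsilon)\big)^k$, each of which has $k+1$ terms.\done

\section{Conclusion}
\label{sec:Conc}

Deterministic sparse Fourier approximation on an interval needs neither quadratically many samples nor any assumption on the spacing of the frequencies. Two questions remain open. The first is whether the overhead can be made polylogarithmic. For the number of samples it would suffice to construct a family as in Theorem~\ref{thm:Hash} with $n^{O(1)}$ members. The second is whether the $l^2$, $l^1/\sqrt k$ bound can be reached deterministically in almost linear time. In our algorithm the only obstacle is the evaluation of a known $k$-term polynomial on the sample set.

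\appendix

\section{Proof of Lemma~\ref{lem:Eval}}
\label{app:Eval}

We use the Taylor series method of \cite{AD}. Set $\theta_0=1/q$ and $Q_0=q$, and absorb $e(\omega\tau)$ into $z_\omega$. It suffices to evaluate $\sum_\omega z_\omega\prod_{i=0}^de(u_i\theta_i\omega)$ for all $|u_i|<Q_i$.

Write $2Q_i\theta_i\omega=m_i(\omega)+\epsilon_i(\omega)$, where $m_i(\omega)\in\Z$ and $|\epsilon_i(\omega)|\le1/2$. Then
$$e(u_i\theta_i\omega)=e\Big(\frac{u_im_i(\omega)}{2Q_i}\Big)\exp\Big(\pi\mathrm{i}\,\epsilon_i(\omega)\frac{u_i}{Q_i}\Big).$$
The last exponent has modulus at most $\pi/2$. Replacing each such factor by $L=O(\log(N/\eta))$ terms of its Taylor series changes the product over $i$ by at most $\eta/N^2$.

The product now has $L^{d+1}$ terms. Each is a function of $u$, times a function of $\omega$, times $\prod_ie(u_im_i(\omega)/(2Q_i))$. Its sum over $\omega$ is found for all $u$ by one pass over the support of $z$ and one FFT of size $2Q_0\times\dots\times2Q_d$. Since $d=O(\log n)$, we have $(2L)^{d+1}=O^*(1)$, and the time bound follows.

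\section{Proof of Lemma~\ref{lem:Markov}}
\label{app:Markov}

By translation and reflection, it suffices to bound $|X'(0)|$ in terms of $R=\sup_{[0,1/2]}|X|$.

Put $h=1/(2k)$. The function $X$ satisfies the difference equation with step $h$ and characteristic polynomial $\prod_j(w-\exp(\lambda_jh))$. So $X(t)$ is a combination of $X(t-h),\dots,X(t-kh)$ whose coefficients have total modulus at most $(1+\exp(Fh))^k\le\exp(k+F)$. By induction, $|X|\le R\exp(l(k+F))$ on $[0,1/2+lh]$. Hence $|X(t)|\le R\exp(\sigma t)$ for all $t\ge0$, where $\sigma=2k(k+F)$.

Let $\lambda_j'=\lambda_j-2\sigma$. These points lie in the left half-plane and satisfy $|\lambda_j'|\le3\sigma$. The Laplace transform of $X(t)\exp(-2\sigma t)$ is
$$\mathcal L(w)=\sum_j\frac{a_j}{w-\lambda_j'},$$
and the growth bound gives $|\mathcal L|\le R/\sigma$ on the closed right half-plane.

The product $\mathcal B(w)=\prod_j(w-\lambda_j')/(w+\overline{\lambda_j'})$ has modulus $1$ on the imaginary axis. The function $\mathcal L\mathcal B$ is analytic in the left half-plane and vanishes at infinity. By the maximum principle, $|\mathcal L\mathcal B|\le R/\sigma$ there.

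On the circle $|w|=12k\sigma$ each factor of $\mathcal B$ has modulus at least $1-1/(2k)$, so $|\mathcal B|\ge1/2$. Thus $|\mathcal L|\le2R/\sigma$ on the whole circle. Finally,
$$|X'(0)|=\Big|\frac1{2\pi\mathrm{i}}\oint_{|w|=12k\sigma}(w+2\sigma)\,\mathcal L(w)\,dw\Big|\le Ck^2\sigma R,$$
which is the required bound.

\end{document}
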